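\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Definition}[Lemma]{Definition}
\def\cX{\mathcal X^1(M)}
\def\cD{\mathcal D}
\def\Ind{\operatorname{Ind}}
\def\Sing{\operatorname{Sing}}
\def\eps{\varepsilon}
\def\av#1{\langle #1\rangle}

\begin{document}
\title{On the multisingular partial hyperbolicity of vector fields away from homoclinic tangencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every vector field on a closed manifold of any dimension is a $C^1$ limit either of vector fields with a homoclinic tangency or of multisingular partially hyperbolic vector fields. This was conjectured by Wen and Yang. It extends to singular flows the theorem of Crovisier, Sambarino and Yang for diffeomorphisms. The structure is robust and covers the whole chain recurrent set. We assume neither isolation, transitivity nor Lyapunov stability, and we put no condition on the indices of the singularities.
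\end{abstract}

\section{Introduction}

A basic question in Palis' program is what hyperbolicity is left when homoclinic tangencies cannot be created by perturbation. For diffeomorphisms, Crovisier, Sambarino and Yang \cite{CSY} showed that the answer is partial hyperbolicity, with a center made of one-dimensional bundles. For three-dimensional flows, Crovisier and Yang \cite{CY} showed that it is singular hyperbolicity. In higher dimensions, Wen and Yang \cite{WY} introduced multisingular partial hyperbolicity, following Bonatti and da Luz \cite{BdL}. They proved it for isolated transitive sets of generic vector fields away from tangencies, and conjectured it for the whole chain recurrent set \cite[Conjecture 1]{WY}. This paper proves their conjecture.

\bigskip

Let $M$ be a closed Riemannian manifold of dimension $d+1$, and $\cX$ the space of its $C^1$ vector fields. The flow of $X$ is $\varphi_t$ and its tangent flow is $\Phi_t$. Over the regular points, $\Phi_t$ induces the \emph{linear Poincar\'e flow} $\psi_t$ on the $d$-dimensional normal bundle $N=X^\perp$. A \emph{critical element} is a singularity or a periodic orbit. If it is hyperbolic, $\Ind$ denotes the dimension of its stable bundle. We write $\overline{HT}$ for the closure of the set of vector fields with a homoclinic tangency of a hyperbolic periodic orbit.

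An invariant splitting $N=G\oplus F$ is \emph{$l$-dominated of index $i$} if $\dim G=i$ and $\|\psi_t|_{G(x)}\|\,\|\psi_{-t}|_{F(\varphi_t x)}\|\le 1/2$ for all $t\ge l$. Following \cite{CLYZ}, such a splitting over the regular points of a compact invariant set $\Lambda$ is \emph{singular dominated} if each singularity $\sigma\in\Lambda$ has
\begin{itemize}
\item either a dominated splitting $E^{ss}\oplus E^{cu}$, with $E^{ss}$ contracting of dimension $i$ and $W^{ss}(\sigma)\cap\Lambda=\{\sigma\}$,
\item or a dominated splitting $E^{cs}\oplus E^{uu}$, with $E^{uu}$ expanding of dimension $d-i$ and $W^{uu}(\sigma)\cap\Lambda=\{\sigma\}$.
\end{itemize}
The trivial splittings $i=0$ and $i=d$ are allowed.

For a hyperbolic singularity $\sigma$, let $k^\sigma$ be a continuous function, positive off $\sigma$, equal to $\|X\|$ near $\sigma$ and constant outside a small neighborhood of $\sigma$. Put $h^\sigma_t=k^\sigma\circ\varphi_t/k^\sigma$. A \emph{reparametrizing cocycle} is a finite product of powers of such cocycles.

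\begin{Definition}\label{d.mph}
A compact invariant set $\Lambda$ with hyperbolic singularities is \emph{multisingular partially hyperbolic} if $N$ has over $\Lambda\setminus\Sing(X)$ a dominated splitting
$$N^{cs}\oplus N_1\oplus\dots\oplus N_k\oplus N^{cu},\qquad \dim N_1=\dots=\dim N_k=1,$$
and there are reparametrizing cocycles $h^s,h^u$ such that $h^s_t\psi_t|_{N^{cs}}$ is uniformly contracting and $h^u_t\psi_t|_{N^{cu}}$ is uniformly expanding. A vector field is \emph{multisingular partially hyperbolic} if its chain recurrent set is a finite disjoint union of such sets.
\end{Definition}

The extremal bundles may be trivial, as happens for sinks and sources.

\begin{theoremalph}\label{t.A}
The multisingular partially hyperbolic vector fields contain an open and dense subset of $\cX\setminus\overline{HT}$. Hence every vector field is accumulated by vector fields with a homoclinic tangency or by multisingular partially hyperbolic ones.
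\end{theoremalph}

The splitting of a class can be read from its invariant measures. An ergodic measure $\mu$ is \emph{regular} if it is not carried by a singularity. Its Lyapunov exponents for $\psi_t$ are denoted by $\chi_1(\mu)\le\dots\le\chi_d(\mu)$. For a singularity $\sigma$ of saddle type, let $\chi^s<0<\chi^u$ be the real parts of eigenvalues closest to zero. Generically $\chi^s+\chi^u\ne0$. The \emph{periodic index} $p(\sigma)$ is $\Ind(\sigma)$ if $\chi^s+\chi^u<0$, and $\Ind(\sigma)-1$ otherwise. For a periodic orbit, $p=\Ind$.

Let $C$ be a chain recurrence class which is nontrivial, that is, not a critical element. Consider the numbers $p(\sigma)$, for the singularities $\sigma\in C$, and the numbers $\#\{i:\chi_i(\mu)<0\}$ and $\#\{i:\chi_i(\mu)\le0\}$, for the regular ergodic measures $\mu$ on $C$. Let $n_-$ be the least and $n_+$ the greatest of them.

\begin{theoremalph}\label{t.B}
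For generic $X\in\cX\setminus\overline{HT}$, every nontrivial chain recurrence class $C$ has the following properties.
\begin{enumerate}
\item $C$ has a singular dominated splitting of each index in $[n_-,n_+]$.
\item $C$ is multisingular partially hyperbolic, with $\dim N^{cs}=n_-$ and $\dim N^{cu}=d-n_+$. So is the maximal invariant set of any nearby vector field in a small neighborhood of $C$.
\item If $C$ contains critical elements, their least periodic index is $n_-$ or $n_-+1$, and their greatest periodic index is $n_+$ or $n_+-1$.
\item If $C$ contains none, then $n_+=n_-+1$ and the center exponent of every invariant measure vanishes.
\end{enumerate}
\end{theoremalph}

\paragraph{Further remarks.}
In \cite[Theorem 5.2]{WY}, isolation ensures that the periodic orbits near the set belong to it, so their domination spreads over the whole set. This is not available for a general class. Gan, Yang and Zheng \cite{GYZ} proved that, generically and away from tangencies, Lyapunov stable nontrivial classes are homoclinic classes. They also proved that singularities of nontrivial classes are Lorenz-like for $X$ or $-X$, which is the condition at $\sigma$ in item 1 for the index $p(\sigma)$.

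Several ideas below come from earlier work. Lemma \ref{l.asym} adapts the asymptotic connections of Crovisier \cite{C1} and Wang \cite{Wa}. Section \ref{s.weak} builds on Liao's selecting argument \cite{L2} and on Wang's dichotomy for weak sets. The use of cycles through weak sets is also from \cite{Wa}. The interpolation of indices follows \cite{ABCDW}, and Section \ref{s.none} uses ideas from Crovisier's central models \cite{C2}.

The main new difficulty comes from singularities whose index equals the dimension of the bundle we wish to contract. Near them, stable discs are cut and the hypotheses of Liao's shadowing lemma fail. We deal with them by contradiction. If a domination is missing, a perturbation creates a connecting orbit which lacks it (Section \ref{s.crit}). Orbits with weak exponents must stay away from this connecting orbit. This leaves room to close them through it, and the resulting periodic orbit is forbidden away from tangencies (Section \ref{s.with}).

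\section{Preliminary}

\paragraph{Connecting lemmas.}
We write $x\dashv y$ if $y$ is chain attainable from $x$. We write $x\prec K$ if there are orbit segments whose initial points tend to $x$ and whose final points tend to $K$; the relation $K\prec x$ is symmetric. For sets, these symbols refer to some point of the set. An \emph{edge} from a hyperbolic critical element $v$ to another one $v'$ is a non-critical orbit in $W^u(v)\cap W^s(v')$. It is a \emph{loop} if $v=v'$.

We use the connecting lemmas in the following local forms; see \cite{C1}, and \cite{GY} and \cite[Section 2.3]{STW} for flows.

\begin{Lemma}[\cite{H,WX,W2,C1}]\label{l.hay}
Let $z$ be a non-critical point of $Y$, and $\eps>0$. There is $T>0$ such that every neighborhood of $\varphi_{[0,T]}(z)$ contains a compact flow box $\Delta$ (a \emph{tube}) and an open neighborhood of $z$ in $\Delta$ (its \emph{core}) with the following property. Let $Y'$ be sufficiently $C^1$-close to $Y$ near $\Delta$, and $p,q\notin\Delta$. Let $a$ be a segment of $Y'$ from $p$ to the core, and $b$ one from the core to $q$. Then some $\eps$-perturbation of $Y'$ supported in $\Delta$ has a segment from $p$ to $q$ which meets $\Delta$ and lies in $a\cup b\cup\Delta$.
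\end{Lemma}

In particular the new segment has time length $O(|a|+|b|+1)$.

\begin{Lemma}[\cite{BC,C1}]\label{l.chain}
Let $K$ be a compact set whose critical elements for $Y$ are hyperbolic. Suppose $x\dashv y$ by chains in $K$, with $x,y$ regular. Then there are $Y_n\to Y$ having segments of positive length from $x$ to $y$, such that these segments and the supports of $Y_n-Y$ accumulate only on $K$.
\end{Lemma}

Suppose that all critical elements of $Y$ are hyperbolic, that $u\in W^u_{loc}(v)\setminus v$, and that $u\dashv x$. Apply Lemma \ref{l.chain}, and then Lemma \ref{l.hay} at $u$. We obtain:
\begin{itemize}
\item[(C)] after an arbitrarily small perturbation, an orbit leaves $W^u_{loc}(v)$ arbitrarily near $u$ and passes arbitrarily near $x$.
\end{itemize}

We also use elementary \emph{pushes}. Suppose that one segment ends and another starts near a regular point, and that the segments we wish to keep do not otherwise meet a fixed flow box around it. Then a perturbation in the box joins the two segments. It depends continuously on their endpoints and tends to zero as these tend to the point.

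\paragraph{Generic results.}
The boundary of an open or closed set is nowhere dense. So, given countably many conditions on vector fields, a generic $X$ satisfies:
\begin{itemize}
\item[(G1)] each closed condition which holds at $X$ holds near $X$, and each open condition which holds arbitrarily near $X$ holds at $X$.
\end{itemize}
Our conditions involve continuations of hyperbolic critical elements, members of countable families of balls and boxes, and rational parameters. There are only countably many of them. We also use the following generic properties \cite{BC,W1,GY}.
\begin{itemize}
\item[(G2)] Critical elements are hyperbolic, and $\chi^s+\chi^u\neq0$ at saddle singularities.
\item[(G3)] If $x,y$ lie in the same class, then $x\prec y$. The class of a critical element $v$ lies in the closures of $W^s(v)$ and of $W^u(v)$.
\item[(G4)] For each regular ergodic $\mu$, some periodic orbits of $X$ converge to $\mu$ as measures and to its support as sets.
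\end{itemize}

\emph{From now on $X\notin\overline{HT}$ is generic and $C$ is a nontrivial chain recurrence class. We let $\cD\subset\{0,\dots,d\}$ be the set of indices of singular dominated splittings on $C$.}

If $C$ contains a critical element, we write $C(Y)$ for the class of its continuation. It is a closed condition that $C(Y)$ meets a compact set which depends continuously on $Y$. By (G1), finitely many given critical elements of $C$ therefore stay in $C(Y)$ for $Y$ near $X$. Likewise, $C(Y)$ keeps meeting a given ball, or a given open piece of a local invariant manifold. Note also that periodic orbits of $Y_n\to X$ which approach $C$ accumulate only on $C$.

\paragraph{Estimation on the periodic orbits.}
Let $\psi^*_t=\psi_t/\|\Phi_t|_{\mathbb RX}\|$ be Liao's rescaled flow. The time average of a function $h$ on a segment or periodic orbit $\gamma$ is denoted by $\av{h}_\gamma$. The next statement is Wen's theorem \cite{W3,W4}, in the flow version \cite[Proposition 2.9]{WY}, averaged over the base point.

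\begin{Proposition}\label{p.wen}
There are $l_0,\eta>0$ such that every periodic orbit of sufficiently long period, of any field near $X$, has an $l_0$-dominated splitting $N^{ss}\oplus N^c\oplus N^{uu}$ with $\dim N^c\le1$ and
$$\av{\log\|\psi_{l_0}|_{N^{ss}}\|}\le-\eta l_0,\qquad \av{\log\|\psi_{-l_0}|_{N^{uu}}\|}\le-\eta l_0 .$$
\end{Proposition}

For a multiple $l$ of $l_0$, let $s_1\le\dots\le s_d$ be the singular values of $\psi_l^*$, and put $h_i=\frac1l\log s_i$. Through the extended linear Poincar\'e flow of \cite{LGW}, $h_i$ is a continuous function of the vector field and of the flow direction in the sphere bundle. For a regular ergodic $\mu$, we have $\int h_i\,d\mu\to\chi_i(\mu)$ as $l\to\infty$.

Write $n^s=\dim N^{ss}$ and $n^{cs}=n^s+\dim N^c$. The rescaling has zero average on a periodic orbit, so for every $l$
\begin{equation}\label{e.wen}
i\le n^s\ \Rightarrow\ \av{h_i}\le-\eta,\qquad i>n^{cs}\ \Rightarrow\ \av{h_i}\ge\eta .
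\end{equation}

For $0<i<d$, call a regular orbit, and each of its points, \emph{$i$-bad} if it has no $l_0$-dominated splitting of index $i$. Such splittings pass to limits. Hence badness is an open condition on the point and on the restriction of the field to a neighborhood of the orbit. From \eqref{e.wen} we get:

\begin{Lemma}\label{l.notbad}
A periodic orbit as in Proposition \ref{p.wen} with $\av{h_i}<\eta$ and $\av{h_{i+1}}>-\eta$ is not $i$-bad.
\end{Lemma}

\paragraph{Dominated splittings at singularities.}

\begin{Lemma}[\cite{LGW}, {\cite[Proposition 2.1]{CLYZ}}]\label{l.lgw}
Let $\sigma$ be a hyperbolic singularity. Suppose a compact invariant set of directions in $T_\sigma M$ meets $E^u$ and has a dominated splitting of index $i<\Ind(\sigma)$ for the extended linear Poincar\'e flow. Then $E^s$ has a dominated splitting $E^{ss}\oplus E^{ws}$ with $\dim E^{ss}=i$. Moreover the set contains no direction $e^{ss}+e^u$ with $0\ne e^{ss}\in E^{ss}$ and $0\ne e^u\in E^u$.
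\end{Lemma}

Let $i\in\cD$. Let $\widehat C$ consist of the flow directions at regular points of $C$, the directions in $E^{cu}$ at its singularities of index $>i$, and the directions in $E^{cs}$ at its singularities of index $\le i$.

\begin{Lemma}[\cite{LGW,BdL}, {\cite[Section 3.2]{CLYZ}}]\label{l.robust}
The set $\widehat C$ is compact and invariant, and $G\oplus F$ extends continuously to it. At a singularity, $G$ and $F$ are the normal projections of $E^{ss}$ and $E^{cu}$, or of $E^{cs}$ and $E^{uu}$. For $Y$ near $X$, orbits contained in a small neighborhood of $C$ have directions close to $\widehat C$, and carry a dominated splitting close to $G\oplus F$.
\end{Lemma}

\paragraph{Invariant discs and shadowing.}
Consider a family of orbit segments in a set with a dominated splitting $G\oplus F$. Their initial points $x$ are \emph{uniformly stable} if, for some common $L,B,\theta>0$,
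$$\prod_{k<n}\|\psi^*_L|_{G(\varphi_{kL}x)}\|\le Be^{-\theta n}$$
as long as $nL$ is at most the length of the segment. \emph{Uniformly unstable} final points are defined with $F$ and the reversed flow. If no segment is specified, we mean the whole half-orbit.

Distances in the normal section at $x$ are measured in units of $\|X(x)\|$. In these units the holonomy maps over a bounded time are defined on balls of uniform size and have uniformly continuous derivatives \cite[Section 2]{GY}. The graph transform \cite{HPS} and Liao's shadowing lemma \cite{L1,G,GY} then give the following standard facts. An \emph{$F$-disc} is a graph of small slope over a ball in $F$.

\begin{Lemma}\label{l.disc}
\begin{enumerate}
\item Uniformly stable points have stable discs of uniform size, tangent to $G$ and depending continuously on the point. The symmetric statement holds for unstable discs.
\item Suppose a segment of length $T$ starts at a uniformly stable point $x$ and ends at a uniformly unstable point $y$. There are uniform $\delta,\delta',\theta'>0$ such that any $F$-disc of radius $\delta$ passing within $\delta'$ of $x$ has a subdisc which the holonomy maps onto an $F$-disc of radius $\delta$ at $y$. At time $t$ its orbits are within $O(e^{-\theta't}+e^{-\theta'(T-t)})$ of the segment.
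\item Suppose such segments have lengths tending to infinity, and both endpoints tend to the same regular point. Then they are shadowed, with error tending to zero, by periodic orbits of index $\dim G$ which have stable and unstable discs of uniform size near that point.
\end{enumerate}
\end{Lemma}

Periodic orbits with uniform discs at points converging to a regular point of $C$ are eventually homoclinically related to one another. Hence they eventually lie in $C$.

\begin{Lemma}\label{l.hyp}
Let $\mu$ be a regular ergodic measure on $C$ with $i$ negative and $d-i$ positive exponents. Then $\mu$ is a limit of periodic orbits of index $i$ contained in $C$.
\end{Lemma}
\begin{proof}
We may assume that $\mu$ is not periodic. By (G4) and Lemma \ref{l.notbad} with $l$ large, its support has a dominated splitting of index $i$. By the ergodic theorem, a set of positive measure consists of uniformly stable and unstable points. Apply Lemma \ref{l.disc}(3) to long close returns of a typical point to this set.
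\end{proof}

\paragraph{Passages near a critical element.}
Let $v$ be a hyperbolic critical element, $z\in W^s_{loc}(v)\setminus v$ and $y\in W^u_{loc}(v)\setminus v$. The inclination lemma gives \emph{passages}: segments near $v$, of length $T\to\infty$, whose endpoints tend to $z$ and $y$.

If $v$ is periodic, a passage can make any large number of turns. If $v$ is a singularity near which the field is linear, with matrix $A$, we use the continuous family
$$t\longmapsto e^{tA}z+e^{(t-T)A}y,\qquad 0\le t\le T .$$
We call this configuration \emph{prepared} if $z$ and $y$ converge to $v$ at the rates $\chi^s$ and $\chi^u$. Finitely many edges can be prepared by an arbitrarily small perturbation: linearize in a tiny ball, and restore and adjust the edges by pushes. No preparation is needed when $v$ is periodic.

\begin{Lemma}\label{l.pass}
For each critical element $v\subset C$ there is $a>0$ with the following property. For $l$ large and $Y$ near $X$, long prepared passages near $v$ satisfy $\av{h_i}<-a$ for $i\le p(v)$, and $\av{h_i}>a$ for $i>p(v)$.
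\end{Lemma}
\begin{proof}
For periodic $v$, the averages approximate its exponents. Let $v$ be a singularity of index $m$. The rescaling contributes $O(1/T)$, so we ignore it. The direction is near $E^s$ during a fraction $\chi^u/(\chi^u-\chi^s)+o(1)$ of the passage, and near $E^u$ during almost all the rest. In both phases the first $m-1$ normal exponents are at most $\chi^s$, and those after the $m$-th are at least $\chi^u$. The $m$-th is $\chi^u$ in the first phase and $\chi^s$ in the second. Its average is therefore $\chi^s+\chi^u$. The errors tend to zero as $l\to\infty$.
\end{proof}

\section{The connections to invariant sets}

\begin{Lemma}\label{l.asym}
Let $Y$ have hyperbolic critical elements. Let $K$ be a compact invariant set, and $x\notin K$ a non-critical point with $x\prec K$. Let $\Theta\supset K$ be a compact set which contains $\varphi_{-1}(x)$ and misses the forward orbit of $x$. Assume that some neighborhood $U$ of $K$ contains the forward orbit of no point of $\Theta\setminus K$. Then there is $Z$ arbitrarily near $Y$, with the same $1$-jet on $\Theta$, for which the $\omega$-limit set of $\varphi_{-1}(x)$ lies in $K$.
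\end{Lemma}
\begin{proof}
Take segments $s_m$ realizing $x\prec K$, and numbers $\eps_n>0$ with small sum. We construct points $z_n$, tubes $\Delta_n$ at $z_n$ for perturbations of size $\eps_n$, and neighborhoods $U_n$ decreasing to $K$. Start with $z_0=x$, $U_0=M$ and a tube $\Delta_0$ disjoint from $\Theta$.

Choose $U_n$ with closure in $U$ and disjoint from the previous tubes. Along a subsequence, the last entrances of the $s_m$ into a smaller neighborhood of $K$ converge to a point $z_n\notin K$. If $z_n$ is critical, replace it by a point of the local unstable manifold along which the $s_m$ later leave it. The forward orbit of $z_n$ lies in $U_n$, so it misses $\Theta$. Choose $\Delta_n\subset U_n\setminus\Theta$.

For each $n$, some $s_m$ contains a segment $b_n\subset U_n$ from the core of $\Delta_n$ to the core of $\Delta_{n+1}$. It misses $\Delta_0,\dots,\Delta_{n-1}$. Apply Lemma \ref{l.hay} successively in $\Delta_0,\Delta_1,\dots$. We get fields $Y_n$ and segments $a_n$ from $\varphi_{-1}(x)$ to the core of $\Delta_{n+1}$, with $a_n\subset a_{n-1}\cup b_n\cup\Delta_n$. The $Y_n$ converge to a field $Z$ with the required jet.

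The lengths of the $a_m$ tend to infinity, since their endpoints tend to the invariant set $K$. For $m\ge n$, the time that $a_m$ spends outside $U_n$ is at most $|a_{n-1}|$. So the forward $Z$-orbit spends a finite time outside each $U_n$.
\end{proof}

The next lemma adds a return connection without destroying the first one.

\begin{Lemma}\label{l.return}
Let $v$ be a hyperbolic critical element of $Y$. Let $K$ be a compact invariant set disjoint from $v$, with hyperbolic critical elements. Let $e\subset W^u(v)$ be an orbit with $\omega(e)\subset K$. Let $L$ be $K$, or the union of $K$ and a backward half-orbit converging to $K$. Assume that $K\dashv v$ for every field near $Y$ with the same $1$-jet on $\Theta=v\cup e\cup L$.

Then there is $Z$ arbitrarily near $Y$, with the same $1$-jet on $v\cup e\cup K$, which has an orbit $e'\subset W^s(v)$ with $\alpha(e')\subset K$.
\end{Lemma}
\begin{proof}
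The fields near $Y$ with the same $1$-jet on $\Theta$ form a Baire space $\mathcal S$. By the Kupka--Smale argument, those whose critical elements are all hyperbolic are residual in $\mathcal S$. Let $\mathcal O_m\subset\mathcal S$ be the open set of fields having a segment from the neighborhood $B(L,2/m)$ to $B(v,2/m)$. We claim that $\mathcal O_m$ is dense for large $m$.

Take $Y'\in\mathcal S$ with hyperbolic critical elements. By Lemma \ref{l.chain}, some fields $Y_n\to Y'$ have segments from $\overline B(L,1/m)$ to $\overline B(v,1/m)$. Shorten them so that only their endpoints lie in these two sets.

Suppose these segments accumulate on a point of $e$. Going backward from this point, $e$ enters $B(v,1/m)$, so the segments must start before that happens. Going forward, $e$ enters $B(L,1/m)$, so they must end before that happens. Thus $e$ visits $\overline B(L,1/m)$ and later $\overline B(v,1/m)$. This is impossible for large $m$.

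So the segments avoid a fixed neighborhood of $\Theta$. Let $\zeta$ be a bump function which vanishes near $\Theta$ and equals $1$ on the segments. Then $Y'+\zeta(Y_n-Y')$ lies in $\mathcal O_m$ and tends to $Y'$. This proves the claim.

A generic field in $\mathcal S$ therefore has a point $x\in W^s_{loc}(v)\setminus v$ with $L\prec x$. Extending the segments backward gives $K\prec x$. Now apply Lemma \ref{l.asym} to the reversed flow, preserving $v\cup e\cup K\cup\varphi_{[1,\infty)}(x)$.
\end{proof}

\begin{Lemma}\label{l.ext}
Let $y\in C$ and suppose that $K=\alpha(y)$ contains no singularity. Then there are $Y_n\to X$ with periodic orbits through $y$ whose measures accumulate only on measures carried by $K$.

Suppose moreover that $f$ is a continuous function of the flow direction, with nonnegative integral for all invariant measures on $K$, and let $\lambda>0$. Then the orbits can be chosen so that the integral of $f$ over the last $t$ units of time before $y$ is at least $-B-\lambda t$, with $B$ independent of $n$ and $t$.
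\end{Lemma}
\begin{proof}
The set $K$ is chain transitive, by chains inside itself. If $y\in K$, apply Lemma \ref{l.chain} to $K$. Otherwise, by (G3) and Lemma \ref{l.asym}, a small perturbation $Z$ which keeps $K$ and the backward orbit of $y$ gives $\omega(y)\subset K$. Apply Lemma \ref{l.chain} to the union of $K$ and the $Z$-orbit of $y$. For fixed $Z$, the resulting periodic orbits consist of excursions of bounded length, separated by arbitrarily long stays near $K$. This gives the first assertion.

By compactness, segments near $K$ of fields near $X$ have $f$-integral at least $-B_1-\lambda t/2$. Going backward from $y$, our orbits reach this neighborhood of $K$ in a time independent of $Z$. After that, each stay is so long that the margin $\lambda t/2$ absorbs the next excursion. This gives the second assertion.
\end{proof}

\section{The critical elements in chain recurrence classes}\label{s.crit}

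We first show that all missing dominations can be seen on a single edge.

\begin{Proposition}\label{p.bad}
Let $I\subset\{0,\dots,d\}\setminus\cD$. Let $v,v'\subset C$ be critical elements, and let $D$ be an open set meeting $C\cap W^u_{loc}(v)\setminus v$. Then there is $Y$ arbitrarily near $X$ with an edge from $v$ to $v'$ which meets $D\cap W^u_{loc}(v)$ and is $i$-bad for all $i\in I$.
\end{Proposition}

\begin{proof}
When $Y$ has an edge, we may make all its critical elements hyperbolic by a perturbation away from the closure of the edge. We always do so.

\emph{Changing the ends.} Suppose $Y$ near $X$ has an edge $e$, between two given critical elements of $C$, which is bad for the indices in $I$. Choose a thin tube, for a tiny perturbation, at a point $x\in e\subset C(Y)$. By (G1), $C(Y)$ meets $D\cap W^u_{loc}(v)\setminus v$. By (C), a much smaller perturbation sends an orbit from $D\cap W^u_{loc}(v)$ to the core. The stable manifold of the final element of $e$ still meets the core. Lemma \ref{l.hay} gives an edge starting at $v$ through $D$, and this edge is still bad. The other end is changed symmetrically.

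So the ends and the set $D$ do not matter. We argue by induction on $I$. For $I=\emptyset$, use (G3) and Lemma \ref{l.hay}. Assume the result for $I_0$, and let $i\notin\cD$.

\emph{Case 1: $C$ contains an $i$-bad point.} Since $C$ is nontrivial and badness is open, we may take this point non-periodic. Choose $\eps$ and a tube $\Delta$ there, disjoint from $v$, whose points are $i$-bad for every field $2\eps$-close to $X$. By (G1) and (G3), both $W^u(v)$ and $C(Y)$ meet the core for all $Y$ near $X$. Take such a $Y$ with a loop $e$ at $v$ which is bad for $I_0$.

If $e$ meets $\Delta$, we are done. Otherwise join a point of $C(Y)$ in the core to a point $x\in e$ by Lemma \ref{l.chain}, and apply Lemma \ref{l.hay} at $x$. After these arbitrarily small perturbations, an orbit of $W^s(v)$ starts in the core of $\Delta$ and ends by following $e$. Lemma \ref{l.hay} in $\Delta$ joins $W^u(v)$ to it. The new loop is $i$-bad because it meets $\Delta$. It is bad for $I_0$ because the last perturbation is supported away from $\overline e$.

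\emph{Case 2: $C$ contains no $i$-bad point.} Then $C$ has a dominated splitting of index $i$, and the condition at some singularity $\sigma$ fails. Reversing time if necessary, assume $i<\Ind(\sigma)$. Since $C$ meets $W^u(\sigma)\setminus\{\sigma\}$, Lemma \ref{l.lgw} gives $E^s=E^{ss}\oplus E^{ws}$ with $\dim E^{ss}=i$. So the failure is that $W^{ss}(\sigma)\cap C\neq\{\sigma\}$. By (G1) this persists.

Take $Y$ near $X$ with a prepared loop $e$ at $\sigma$ which is bad for $I_0$. In the linear chart choose $y\in e\cap E^u$ and $0\ne z\in E^{ss}\cap C(Y)$. Then $z\notin e$. Choose a tube $\Delta$ at $z$, disjoint from $\overline e$.

Near $y$, the manifold $W^s(\sigma)$ cuts a cross-section in a disc of dimension $\Ind(\sigma)-1\ge i$. Perturbing $DY$ along $e$, before choosing $z$ and $\Delta$, we arrange that the $E^{ss}$-coordinate is a submersion on this disc. For large $\tau$ the disc then contains a point near $y$ with
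$$x^{ss}=e^{\tau A}z,\qquad |x^{ws}|=O(|x^{ss}|).$$
Along its backward orbit, $|x^{ws}|/|x^{ss}|$ decreases exponentially. So after time $\tau$ this orbit is at $z+o(1)$, in the core of $\Delta$. At a time when $|x^{ss}|=|x^u|$, its direction accumulates, as $\tau\to\infty$, on directions $e^{ss}+e^u$ with both components nonzero.

For each $\tau$, use (C) with a perturbation so small that this segment of $W^s(\sigma)$ is almost unchanged, while $W^u(\sigma)$ now meets the core. Lemma \ref{l.hay} in $\Delta$ gives a loop $e_\tau$ which contains the part of the segment after $\Delta$. It is bad for $I_0$ when $\tau$ is large. If $e_\tau$ were not $i$-bad for a sequence $\tau\to\infty$, the splittings would converge to a dominated splitting over the orbit closure of some $e^{ss}+e^u$. This contradicts Lemma \ref{l.lgw}.
\end{proof}

\begin{Proposition}\label{p.interval}
Let $0<i<d$. Then $i\in\cD$ in each of the following cases.
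\begin{enumerate}
\item For some $l$, a periodic orbit $v\subset C$ has $\av{h_i}_v<\eta$ and $\av{h_{i+1}}_v>-\eta$.
\item There are critical elements $v,v'\subset C$ with $p(v)\le i\le p(v')$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Suppose $i\notin\cD$. In the first case, or if $i=p(v)$ for a critical element $v\subset C$, take a prepared $i$-bad loop at $v$. Close it by a long passage and two pushes. The resulting periodic orbit is $i$-bad. Its averages contradict Lemma \ref{l.notbad}, by the hypothesis or by Lemma \ref{l.pass}.

Now let $p(v)<i<p(v')$. Take an $i$-bad edge from $v$ to $v'$. By (G1) and Lemma \ref{l.return} we can add an edge from $v'$ to $v$. Prepare both edges, and close the cycle by passages of large lengths $T$ near $v$ and $T'$ near $v'$. All the resulting periodic orbits are $i$-bad.

By Lemma \ref{l.pass}, $\av{h_i}$ is positive when $T\gg T'$ and negative when $T'\gg T$. It varies continuously with the length of a passage near a singularity. It changes by $o(1)$ when a turn is added near a periodic orbit. So one of these orbits has $|\av{h_i}|<\eta$. Since $h_{i+1}\ge h_i$, this contradicts Lemma \ref{l.notbad}.
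\end{proof}

\section{The weak sets in chain recurrence classes}\label{s.weak}

This section treats two situations together. Each comes with an index $i$, a measure $\mu$ and a compact invariant set $P\subset C$.

\begin{description}
\item[Situation I.] $C$ contains critical elements, and $c$ is one of least periodic index $j$. We have $i\in\cD$ with $1\le i\le j$, and $\mu$ is a regular ergodic measure on $C$ with $\chi_i(\mu)\ge0$. Moreover $i<j$ or $j-1\notin\cD$. We put $P=C$.
\item[Situation II.] $C$ contains no critical element. By Lemma \ref{l.hyp}, every ergodic measure on $C$ has a zero exponent. We let $i$ be the least integer such that $\chi_i(\mu)=0$ for some ergodic $\mu$ on $C$. We let $P$ be the union of the orbits in $C$ having $l_0$-dominated splittings of both indices $i-1$ and $i$.
\end{description}

We will show that Situation I is impossible, and that $P=C$ in Situation II.

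In Situation II, let $\nu$ be ergodic with $\chi_k(\nu)=0$. By \eqref{e.wen} with $l$ large, the periodic orbits given by (G4) have $n^s=k-1$ and $n^{cs}=k$. So either $k=i$ and $\nu$ is carried by $P$, or $k>i$ and $\int h_i\,d\nu\le-\eta$ for every $l$. In both cases $\chi_{i-1}(\nu)<0$ if $i>1$.

\paragraph{Two functions.}
Let $G\oplus F$ be the dominated splitting of index $i$ on $P$, extended to the maximal invariant set of a small neighborhood. Domination gives an integer $b$, independent of $l$, such that $s_i\le\|\psi^*_l|_G\|\le e^bs_i$ for large $l$. Put
$$f=h_i+b/l,\qquad S_t(x)=\int_0^tf(\varphi_sx)\,ds .$$
There is $\kappa>0$ such that, for every large $l$, some $B$ and all $t\ge0$,
\begin{equation}\label{e.sum}
\begin{aligned}
\log\|\psi^*_t|_{G(x)}\|&\le S_t(x)+B,\\
\log\|\psi^*_{-t}|_{F(\varphi_tx)}\|&\le-S_t(x)-\kappa t+B .
\end{aligned}
\end{equation}
To see this, cut the segment into blocks of length $l$ and average over the position of the cuts. Now apply \eqref{e.sum} to blocks of a large fixed length. It shows that a bound $S_t\le-\theta t+O(1)$ gives uniform stability. Similarly, a lower bound $-\kappa t/2-O(1)$ for the backward integrals gives uniform instability.

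In Situation I, every singularity of $C$ has index at least $i$. Call it \emph{borderline} if its index equals $i$. Then $i=j$, $\chi^s+\chi^u<0$, and $E^{cs}$ is the sum of $E^s$ and an unstable line of exponent $\chi^u$.

Fix a small $r_0$. Let $\rho_0=\log^+(r_0/\|X\|)$ near the borderline singularities, and $\rho_0=0$ elsewhere. Define the \emph{depth} $\rho$ and the function $g$ by
$$\rho=\frac1l\int_0^l\rho_0\circ\varphi_s\,ds,\qquad g=f-2\dot\rho,\qquad A_t(x)=\int_0^tg(\varphi_sx)\,ds,$$
where the dot is the derivative along the flow. Thus
$$S_t(x)=A_t(x)+2\rho(\varphi_tx)-2\rho(x).$$
The functions $f$ and $g$ are bounded and have the same integral for regular ergodic measures.

Fix a small $\lambda_0>0$, less than half the constants of Lemma \ref{l.pass} for $c$ and for the singularities of $C$. Fix a much smaller $\eps<\eta/20$. Take $l$ large, with $b/l<\min(\lambda_0,\eta/20)$. Then take small isolating boxes $V_\sigma$ around the singularities of $C$, with union $V$, such that:
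\begin{itemize}
\item[(V1)] $g\le-\lambda_0$ in $V$.
\item[(V2)] If $\sigma$ is borderline, then in $V_\sigma$ the flow $\psi^*$ expands $F$ uniformly, and
$$f-\dot\rho\le\chi^u+\eps,\qquad f-2\dot\rho\le\chi^s+\chi^u+\eps\le-\lambda_0 .$$
\item[(V3)] If $\sigma$ is borderline, then in a thin cone around $W^s_{loc}(\sigma)$ in $V_\sigma$ we have $\dot\rho>0$ and $f-\dot\rho\ge\chi^u-\eps>0$.
\end{itemize}
Here (V1) and (V2) concern orbits which stay near $C$, while (V3) holds at all regular points of the cone.

These estimates follow from Lemma \ref{l.robust}. At a singularity which is not borderline, $G$ corresponds to $E^{ss}$, which is dominated by the flow direction. At a borderline one, $F$ corresponds to $E^{uu}$, which dominates the flow direction. Up to small errors, $f-\dot\rho$ and $f-2\dot\rho$ are bounded there by the growth rates of lengths and of areas in $E^{cs}$. For a direction in $E^s$, the $i$-th normal exponent is $\chi^u$, which gives (V3).

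In Situation II we put $V=\emptyset$, $\rho=0$ and $\lambda_0=1$. In both situations we finally fix a rational $\lambda>0$ with $20\lambda<\min(\eta,\kappa,\lambda_0)$.

\begin{Definition}
A nonempty compact invariant set $K\subset C$ without singularities is \emph{weak} if $\int f\,d\nu\ge0$ for all invariant measures $\nu$ on $K$. A point $y\in C$ is \emph{clean} if $\alpha(y)$ is weak.
\end{Definition}

\begin{Lemma}\label{l.gap}
No regular ergodic measure $\nu$ on $C$ has $\int f\,d\nu\in(-4\lambda,0)$. The maximal invariant subset of $C$ in a small closed neighborhood of a weak set is weak. Clean points belong to $P$.
\end{Lemma}
\begin{proof}
In Situation I, such a measure would be hyperbolic of index $i$, by \eqref{e.sum}. Lemma \ref{l.hyp} would give a periodic orbit in $C$ of index $i$ with $-\eta<\av{h_i}<0$. Then $i=j$, and $j-1\in\cD$ by Proposition \ref{p.interval}(1). This is excluded.

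In Situation II, the discussion above shows that $\int f\,d\nu\le-\eta+b/l$ if $\chi_i(\nu)\ne0$, and that $0\le\int f\,d\nu\le2b/l$ if $\chi_i(\nu)=0$.

The second assertion follows from the first, because invariant measures near a weak set have integral greater than $-\lambda$. The third needs proof only in Situation II. There the periodic orbits of Lemma \ref{l.ext} through a clean point have long periods and $|\av{h_i}|<\eta$. By Lemma \ref{l.notbad}, they are $l_0$-dominated with indices $i-1$ and $i$.
\end{proof}

\paragraph{Records and peaks.}
Along an orbit put $u(t)=A_t+\lambda t$. Assume that $u(t)\to-\infty$ as $t\to-\infty$. This holds for clean orbits and for $\mu$-typical ones. Let $\bar u(t)=\sup_{s\le t}u(s)$. We call $t$, or the corresponding point,
\begin{itemize}
\item a \emph{record} if $u(t)=\bar u(t)$;
\item a \emph{peak} if $u(t)+2\rho(\varphi_tx)\ge\bar u(t)$.
\end{itemize}
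Records are peaks, and by (V1) they lie outside the interior of $V$. A \emph{gap} is a component of the complement of the set of records. The function $\bar u$ is constant on gaps. Let $H$ be a Lipschitz constant for all the functions $u$.

\begin{Lemma}\label{l.peak}
\begin{enumerate}
\item Peaks are uniformly unstable. So are the first exits from $V_\sigma$ which follow peaks in $V_\sigma$, for $\sigma$ borderline.
\item If $s$ is a record and the peaks in $[s,t]$ have depth at most $R$, then
$$S_{t-s}(\varphi_sx)\le\bar u(t)-\bar u(s)-\lambda(t-s)+2R .$$
\end{enumerate}
\end{Lemma}
\begin{proof}
If $t$ is a peak and $s<t$, then $S_{t-s}(\varphi_sx)\ge-\lambda(t-s)-2\rho(\varphi_sx)$. The depth is bounded outside the borderline boxes. So \eqref{e.sum} gives the required backward contraction of $F$ down to any time $s$ outside these boxes. If $\varphi_sx$ lies in such a box, use this estimate down to the next exit from the box, and (V2) on the remaining piece. The same use of (V2) handles the exit after a peak.

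For the second item, note that $u+2\rho\le\bar u+2R$ on $[s,t]$.
\end{proof}

The proof of item 1 also applies on a finite segment, and allows a bounded error in the definition of a peak.

\begin{Lemma}\label{l.liao}
Assume that $C$ contains no weak set. Then every orbit in $P$ with $u(t)\to-\infty$ as $t\to-\infty$ has peaks of arbitrarily large depth at negative times.
\end{Lemma}
\begin{proof}
For each $m$ there is $N(m)$ such that a gap of length at least $m$ starts within time $N(m)$ after any record. Otherwise there would be arbitrarily long segments in which every point comes at most $m$ after a record. They stay away from the singularities, and all their subsegments satisfy $A_t\ge-\lambda t-Hm$. In the limit they give a compact invariant set, which is weak by Lemma \ref{l.gap}.

Suppose that the peaks at negative times have depth at most $R$. Given $r$, choose $m_1\ge\dots\ge m_r\ge r$ with $\lambda m_k/2\ge HN(m_{k+1})$. Start from a record in the far past. Choose successively gaps of lengths at least $m_1,\dots,m_r$, starting at times $t_1<\dots<t_r$, with $t_{k+1}$ within $N(m_{k+1})$ of the end of the preceding gap. During this process $\bar u$ increases by at most $H\sum N(m_k)$. So the process stays in negative times if we start early enough.

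On $[t_k,t_{k+1}]$ the function $\bar u$ is constant for a time at least $m_k$, and then increases by at most $\lambda m_k/2$. Hence $\bar u(t)-\bar u(t_k)\le\lambda(t-t_k)/2$ for all $t\in[t_k,t_r]$. By Lemma \ref{l.peak}, each segment $[t_k,t_{k'}]$ has a uniformly stable start and a uniformly unstable end. Its $g$-average lies in $[-\lambda,-\lambda/2]$.

The $r$ records stay away from the singularities, and two of them are arbitrarily close when $r$ is large. Lemma \ref{l.disc}(3) gives a periodic orbit in $C$ with $-2\lambda<\av{f}<0$. This contradicts Lemma \ref{l.gap}.
\end{proof}

\begin{Proposition}\label{p.select}
At least one of the following holds.
\begin{itemize}
\item[(a)] $C$ is weak.
\item[(b)] The unstable disc of a clean record meets transversally the stable disc of a uniformly stable point of $P$.
\item[(c)] A clean point lies in the stable manifold of a singularity.
\item[(d)] There are a borderline singularity $\sigma_2$ and uniformly unstable clean points $y_n$ converging to a point $y_*\in C\cap W^u_{loc}(\sigma_2)\setminus\{\sigma_2\}$.
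\item[(e)] There are $\theta>0$, borderline singularities $\sigma_1,\sigma_2$, and orbit segments with $\av{f}\ge-2\lambda$ as follows. The $n$-th segment starts on the boundary of $V_{\sigma_1}$ and stays in $V_{\sigma_1}$ up to a point $x_n$, where $x_n\to\sigma_1$. It satisfies $S_t(x_n)\le-\theta t$ up to its end. Its final point $y_n$ is uniformly unstable along the segment, and $y_n\to y_*\in C\cap W^u_{loc}(\sigma_2)\setminus\{\sigma_2\}$. The segments lie either in the support of $\mu$, or in periodic orbits with $\av{f}>-2\lambda$ which accumulate only on $C$.
\end{itemize}
\end{Proposition}

\begin{proof}
\emph{Case 1: there is a weak set.} Suppose that peaks on clean orbits have unbounded depth. If one of them never leaves its box, we have (c). Otherwise the subsequent exits give (d), by Lemma \ref{l.peak}. So assume that these peaks have depth at most $R$.

Suppose that clean orbits have arbitrarily long, or infinite, gaps. The records $y_n$ which start these gaps are uniformly unstable, and $S_t(y_n)\le-\lambda t+2R$ during the gap. A limit point of the $y_n$ is regular, belongs to $P$ and is uniformly stable. This gives (b).

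Otherwise the gaps on clean orbits have bounded length. As in the proof of Lemma \ref{l.liao}, the closure $W$ of the set of clean points is then weak. It contains every weak set, so by Lemma \ref{l.gap} it is the maximal invariant subset of $C$ in some neighborhood. Suppose $W\neq C$. Take chains in $C$ from $W$ to a point outside $W$, and a limit of their first exits from a smaller neighborhood. This is a point $y\in C\setminus W$ with $\alpha(y)\subset W$. It is clean, which is absurd. So (a) holds.

\emph{Case 2: there is no weak set.} By Lemma \ref{l.liao}, a $\mu$-typical orbit makes arbitrarily deep visits to a borderline box. Let $x$ be the entrance point of such a visit. All limits below are taken along a subsequence, as the depth of the visit tends to infinity.

We have $A_t(x)\le-\lambda_0t$ during the visit, and $A_t(x)/t\to\int f\,d\mu\ge0$ as $t\to\infty$. So there is a first $T>0$ with $A_T(x)=-\lambda T/4$. Moreover $T\to\infty$, and $\varphi_Tx$ is outside the interior of $V$.

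Let $t_1$ maximize $S_t(x)+\lambda t/8$ on $[0,T]$. Then $S_t(\varphi_{t_1}x)\le-\lambda t/8$ for $0\le t\le T-t_1$. The points $x$ converge to the local stable manifold, so by (V3) the maximum tends to infinity. Since $S_t(x)+\lambda t/8\le2\rho(\varphi_tx)$ on $[0,T]$, the depth at time $t_1$ tends to infinity. In particular $T-t_1\to\infty$. Let $t_0\ge0$ be the entrance time of the visit containing $t_1$. By the choice of $T$, the $g$-average on every interval $[t,T]\subset[0,T]$ is at least $-\lambda/4$.

Let $\varphi_Tx\to w$. Along the orbit of $w$ we have $u(t)\le3\lambda t/4$ for $t\le0$. By Lemma \ref{l.liao}, this orbit has arbitrarily deep peaks at negative times. Fix one, at time $-s$. Then $T-s$ is eventually a peak of the segment $[0,T]$, up to an error $1$. Indeed, $u(t)-u(T)\le-3\lambda(T-t)/4$ on $[0,T]$, so only a bounded range of times before $T$ matters, and on this range the segments converge to the orbit of $w$.

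The exit which follows $T-s$ occurs no later than $T$, and it is uniformly unstable along the segment. Keep the segment from $t_0$ to this exit. Both ends have bounded depth, so its $f$-average is eventually greater than $-2\lambda$. Taking deeper and deeper peaks and a diagonal sequence gives (e), with $x_n=\varphi_{t_1}x$ and $\theta=\lambda/8$.
\end{proof}

\section{The classes with critical elements}\label{s.with}

\begin{Proposition}\label{p.with}
Situation I does not occur. In other words, let $j$ be the least periodic index in $C$, and let $i\in\cD$ with $1\le i\le j$. If a regular ergodic measure on $C$ has $\chi_i\ge0$, then $i=j$ and $j-1\in\cD$.
\end{Proposition}

We assume Situation I throughout this section, and derive a contradiction.

\begin{Lemma}\label{l.de}
Alternative (d) or (e) of Proposition \ref{p.select} holds.
\end{Lemma}
\begin{proof}
Alternative (a) is impossible, since $c$ is a singularity or has negative $f$-average. Assume (b) or (c). Let $y$ be the clean point concerned, and $K=\alpha(y)$. We first construct fields $Y$ arbitrarily near $X$, with the same $1$-jet on $K$, which have orbits from $v$ to $K$ and from $K$ to $v$. Here $v$ is $c$ or a singularity.

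In case (c), let $v$ be the singularity. The orbit of $y$ goes from $K$ to $v$. Apply Lemma \ref{l.asym} to a point $x\in C\cap W^u(v)\setminus v$, preserving $v$, $K$, the orbit of $y$ and the backward orbit of $\varphi_{-1}x$.

In case (b), let $v=c$. In a cross-section around the intersection point take a box $R^G\times R^F$, from a fixed countable family, such that the stable disc crosses it as a graph over $R^G$ and the unstable disc as a graph over $R^F$. Consider the condition:
\begin{quote}
every continuous graph over $R^F$ in the box contains a point $x$ with $x\dashv c$.
\end{quote}
It is a closed condition on the vector field. It holds for $X$, since by Brouwer's theorem every such graph meets the stable disc. By (G1) it holds near $X$.

Let $L$ be the union of $K$ and the backward orbit of $y$. For a field near $X$ with the same $1$-jet on $L$, the unstable disc of $y$ persists and still crosses the box. Its points converge to $K$ in the past. So $K\dashv c$ for all these fields. Lemma \ref{l.asym} gives an orbit from $c$ to $K$ while preserving $L$, and Lemma \ref{l.return} gives the return orbit.

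In both cases, prepare the two connections at $v$. Since $K$ is chain transitive by chains inside itself, Lemma \ref{l.chain} joins them by a segment of arbitrarily large length $T$ which spends almost all its time near $K$. Close it by a passage of length $T'$ near $v$ and two pushes. If $T\gg T'$, the $f$-average is greater than $-\lambda/2$. If $T'\gg T$, it is less than $-2\lambda$, by Lemma \ref{l.pass}. As in Proposition \ref{p.interval}, an intermediate $T'$ gives an average in $(-2\lambda,-\lambda/2)$.

After a further perturbation this orbit is hyperbolic. By (G1), $X$ itself has periodic orbits $\gamma_n$ which accumulate only on $C$, with averages $m_n\in(-2\lambda,-\lambda/2)$. Choose $x_n\in\gamma_n$ at a maximum of the periodic function $S_t-m_nt$. Forward integrals of $f$ from $x_n$ are at most $m_nt$, and backward integrals are at least $m_nt$. So the $x_n$ are uniformly stable and unstable.

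If the $x_n$ had a regular limit point, some $\gamma_n$ would lie in $C$, contrary to Lemma \ref{l.gap}. So a subsequence converges to a singularity $\sigma$. It is borderline, because $f(x_n)=m_n>-\lambda_0$. Start at the entrance of the visit to $V_\sigma$ containing $x_n$, go many times around $\gamma_n$, and stop at the exit of the same visit. This exit is uniformly unstable by (V2). We have obtained (e).
\end{proof}

Both (d) and (e) require a borderline singularity. This proves Proposition \ref{p.with} when $i<j$. From now on $i=j$ and $j-1\notin\cD$. Let $i_0\le j-2$ be the largest element of $\cD$ below $j$, and put
$$I=\{i_0+1,\dots,j-1\}.$$
Let $\Omega(Y)$ be the complement of the set of regular points which are bad for all indices in $I$. It is compact and invariant, it contains the singularities, and it depends upper semicontinuously on $Y$.

\begin{Lemma}\label{l.omega}
Let $Y$ be near $X$. Every periodic orbit of $Y$ with long period which passes near $C$ and has $\av{h_j}>-\eta$ is contained in $\Omega(Y)$.
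\end{Lemma}
\begin{proof}
First, every regular ergodic $\nu$ on $C$ has $\chi_{i_0+1}(\nu)\le0$. Indeed, if $i_0\ge1$, then $\chi_{i_0}(\nu)<0$ by the case of Proposition \ref{p.with} already proved. So if $\chi_{i_0+1}(\nu)>0$, Lemma \ref{l.hyp} gives a periodic orbit in $C$ of index $i_0<j$, which is impossible.

Second, the singularities of $C$ have index at least $j\ge i_0+2$. So any ergodic measure on the directions above one of them has at least $i_0+1$ negative exponents for the extended, unrescaled, linear Poincar\'e flow.

Suppose that long periodic orbits of $Y_n\to X$ with $n^{cs}\le i_0$ approach $C$. Apply \eqref{e.wen} to the unrescaled singular values, pass to a limit measure on the sphere bundle, and let $l\to\infty$. The $(i_0+1)$-th exponent of this measure has integral at least $\eta$. This contradicts the two facts above.

So the orbits in the statement have $n^{cs}\ge i_0+1$. They have $n^s\le j-1$, by \eqref{e.wen}. Since $n^{cs}-n^s\le1$, one of the numbers $n^s,n^{cs}$ belongs to $I$.
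\end{proof}

By (G4), the support of $\mu$ lies in $\Omega(X)$; note that $\mu$ is not periodic, since $\chi_j(\mu)\ge0$. Hence the segments of (e) eventually lie in $\Omega(X)$. So do the orbits of the points $y_n$ in (d), by Lemma \ref{l.ext}. The periods involved are long, because the orbits come close to a singularity.

In cases (d) and (e), the point $y_*$ is uniformly unstable. Its unstable disc lies in $W^u(\sigma_2)$ and has dimension $d-j=\dim W^u(\sigma_2)-1$. Moving a smaller disc by the flow for a short time thus gives a neighborhood of $y_*$ in $W^u(\sigma_2)$. Choose a ball $D\ni y_*$, from a countable base, such that $D\cap W^u_{loc}(\sigma_2)$ lies in this neighborhood. In case (d) put $\sigma_1=\sigma_2$.

\begin{Definition}
A field $Y$ has \emph{property (Q)} if the following holds for all regular points $z\in W^s_{loc}(\sigma_1)$ and $y\in D\cap W^u_{loc}(\sigma_2)$, and all $\delta>0$. Some field $\delta$-close to $Y$ has a segment from $B(z,\delta)$ to $B(y,\delta)$, of length $T>1/\delta$, with $\av{h_j}\ge-\eta/2$, which lies in $B(\Omega(Y),\delta)$ during the time interval $[\delta T,(1-\delta)T]$.
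\end{Definition}

This is a closed condition, because the local manifolds vary continuously and $\Omega$ varies upper semicontinuously.

\begin{Lemma}\label{l.Q}
$X$ has property (Q).
\end{Lemma}
\begin{proof}
\emph{Case (d).} The unstable discs of the $y_n$ converge to that of $y_*$. So there is a point $y'$ arbitrarily near $y$ whose $\alpha$-limit set is $K=\alpha(y_n)$ for some large $n$. The set $K$ is weak and lies in $\Omega(X)$.

By Lemma \ref{l.asym}, a small perturbation which keeps $K$ and the backward orbit of $y'$ makes an orbit of $W^u(\sigma_1)$ converge to $K$. Fix a passage from near $z$ to this orbit, joined to it by a push. Lemma \ref{l.chain} continues it to $y'$ by an arbitrarily long segment, which stays near $K$ except during bounded initial and final times. In the limit, the $h_j$-average is at least $-b/l$. This gives (Q).

\emph{Case (e).} No perturbation is needed here. By density we may assume that $z$ converges to $\sigma_1$ at the rate $\chi^s$. Use $C^1$ coordinates $(x^s,x^u)$ near $\sigma_1$ in which the local invariant manifolds are the coordinate spaces.

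Since $f(x_n)<0$, (V3) shows that $|x_n^s|/|x_n^u|$ is bounded. So after a large fixed time $t_0$ this ratio is as small as we wish, and it remains so until the exit from $V_{\sigma_1}$. Let $t_n\ge t_0$ maximize $S_t(x_n)+\theta t/2$ among the times $t\ge t_0$ of the segment. These times are bounded, because $S_t(x_n)\le-\theta t$. The points $x_n'=\varphi_{t_n}x_n$ satisfy $S_t(x'_n)\le-\theta t/2$ up to the end.

Thus the constants of Lemma \ref{l.disc}(2) for the segments from $x_n'$ to $y_n$ do not depend on $t_0$. We may therefore assume that the rescaled distance from $x_n'$ to $W^u_{loc}(\sigma_1)$ is much smaller than $\delta'$. By Lemma \ref{l.robust}, the direction at $x_n'$ is then close to the weak unstable line, and $F(x_n')$ is close to the normal part of $E^u$.

Take a disc through $z$ of dimension $\dim E^u$, transverse to $W^s_{loc}(\sigma_1)$. Choose $\tau_n$ with $|\varphi_{\tau_n}z|=\delta''|x_n'|$, where $\delta''\ll\delta'$ is fixed. By the inclination lemma, the image of the disc at time $\tau_n$ contains a graph over a fixed ball of $E^u$ which passes through $\varphi_{\tau_n}z$ and has slope tending to zero. This graph cuts the normal section at $x_n'$ in an $F$-disc passing within $\delta'$ of $x'_n$.

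Apply Lemma \ref{l.disc}(2). The image discs at $y_n$ converge to the unstable disc of $y_*$. So we obtain segments of $X$ from points tending to $z$ to points tending to $y$. Each consists of two parts:
\begin{itemize}
\item a part of length $\tau_n$ which approaches $\sigma_1$ and lies, except for a bounded time, in the cone of (V3);
\item a part which shadows the given segment from $x_n'$ to $y_n$, with an error that decays exponentially away from the two ends.
\end{itemize}
Apart from bounded initial and final times, they are as close to $\Omega(X)$ as we wish.

It remains to estimate their averages. Put $\rho_n=\rho(x_n)$ and $\tau=\rho_n/|\chi^s|$. Then $\tau_n=\tau+o(\tau)$. Let $t$ and $T$ be the lengths of the given segment before and after $x_n$, and let $S'$ and $S''$ be the corresponding integrals of $f$. By (V2), $S'+2\lambda t$ is bounded, up to $O(1)$, by each of
$$(\chi^u+\eps+2\lambda)t+\rho_n\qquad\text{and}\qquad(\chi^s+\chi^u+\eps+2\lambda)t+2\rho_n .$$
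The first expression increases with $t$, the second decreases, and they agree at $t=\tau$. Since $S'+S''\ge-2\lambda(t+T)$, we get
$$S''\ge-2\lambda T-(\chi^u+\eps+2\lambda)\tau-\rho_n-O(1).$$
By (V3), the first part of the new segment has integral at least $(\chi^u-\eps)\tau+\rho_n-o(\tau)$. The second part has integral $S''+o(T)$. The sum is at least $-(2\lambda+2\eps+o(1))(T+\tau)$. Since $\lambda$, $\eps$ and $b/l$ are less than $\eta/20$, we have $\av{h_j}\ge-\eta/2$ for large $n$.
\end{proof}

\begin{proof}[The proof of Proposition \ref{p.with}]
By Lemma \ref{l.Q} and (G1), every field near $X$ has property (Q). By Proposition \ref{p.bad}, one such field $Y$ has an edge $e$ from $\sigma_2$ to $\sigma_1$ which is bad for all indices in $I$ and contains a point $y\in D\cap W^u_{loc}(\sigma_2)$. Take a later point $z\in e\cap W^s_{loc}(\sigma_1)$.

The edge $e$ misses $\Omega(Y)$. At a point of $e$ between $y$ and $z$, choose a perturbation size $\eps'$ and a tube $\Delta$ so that $\Delta$ misses $\Omega(Z)$ for every $Z$ which is $2\eps'$-close to $Y$.

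Take the segment given by (Q) with $\delta$ very small, and prolong it along $e$ at both ends. It now starts and ends in the core of $\Delta$. Its middle part $[\delta T,(1-\delta)T]$ misses $\Delta$. By Lemma \ref{l.hay}, a perturbation $Z$ joins the end of the middle part to its beginning, through $\Delta$, in time $O(\delta T+1)$.

We obtain a periodic orbit with long period which passes near $C$ and has $\av{h_j}>-\eta$. It meets $\Delta$, so it is not contained in $\Omega(Z)$. This contradicts Lemma \ref{l.omega}.
\end{proof}

\section{The classes without critical elements}\label{s.none}

\begin{Proposition}\label{p.none}
In Situation II, $C$ is weak. Hence $P=C$, and $\chi_i(\nu)=0$ for every ergodic measure $\nu$ on $C$.
\end{Proposition}

On $P$ we have a dominated splitting $E\oplus N^c\oplus F$, with $G=E\oplus N^c$ and $\dim N^c=1$. The bundle $E$ is uniformly contracted, since all its exponents are negative. These properties extend to the maximal invariant set of a neighborhood of $P$. Near a weak set, $F$ is uniformly expanded.

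Over this maximal invariant set, fix a continuous family of $C^1$ arcs in the normal sections, tangent to $N^c$ and locally invariant under the holonomy \cite{HPS,GY}. We call their subarcs \emph{center arcs}. The \emph{strong} stable and unstable discs are those associated with $E$ and $F$.

We use the usual intersection property, as in \cite{C2}. Suppose that the points of a nondegenerate center arc have strong stable discs of uniform size. Then the union of these discs meets every $F$-disc of uniform size centered sufficiently near the middle of the arc. The symmetric statement also holds.

\begin{Lemma}\label{l.noarc}
Let $K$ be a weak set and $U$ a small neighborhood of $K$. Then $C$ contains no nondegenerate center arc whose backward orbit stays in $U$.
\end{Lemma}
\begin{proof}
Let $J$ be such an arc. By Lemma \ref{l.gap}, its points are clean and belong to $P$. So they have strong stable and strong unstable discs of uniform size.

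Apply Lemma \ref{l.ext} to the middle point $y$ of $J$. The resulting periodic orbits have long periods and $|\av{h_i}|<\eta$. Their backward integrals of $f$ from $y$ are at least $-B-\lambda t$. Make these orbits hyperbolic by a small perturbation, and weaken the bound to a strict one with $-B-1-2\lambda t$. These conditions then persist.

By (G1), $X$ has periodic orbits $\gamma_n$ with the same properties, at points $p_n\to y$. By Lemma \ref{l.notbad} they accumulate only on $P$, so their strong stable discs have uniform size. By \eqref{e.sum}, the strong unstable discs at $p_n$ have uniform size too. For large $n$, the strong stable disc of $p_n$ meets the strong unstable disc of a point of $J$, and conversely. Thus $\gamma_n\subset C$, contrary to the assumption on $C$.
\end{proof}

\begin{proof}[The proof of Proposition \ref{p.none}]
There are no singularities in $C$, so by Proposition \ref{p.select} it suffices to exclude (b). Let $y$ be the intersection point in (b). It belongs to $C$ and is clean. Its forward orbit is asymptotic to that of a uniformly stable point, so a small center arc around $y$ is contracted to zero. Put $K=\alpha(y)$. Choose a small $\delta>0$ such that $B(K,3\delta)$ lies in the neighborhood of Lemma \ref{l.noarc}. Replacing $y$ by a backward iterate, assume that its backward orbit lies in $B(K,\delta)$.

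\emph{Step 1: stable center arcs along $K$.} Fix one side of the center direction along the orbit of $y$. Call a center arc issuing from $\varphi_{-t}y$ on this side \emph{admissible} if all its forward images have length at most $\delta$, and these lengths tend to zero. Let $\ell(t)>0$ be the supremum of the lengths of admissible arcs. The function $\ell$ is continuous.

Suppose $\ell(t_n)\to0$ with $t_n\to\infty$. Fix $0<\delta_1<\ell(0)$, and let $s_n<t_n$ be the last time with $\ell(s_n)=\delta_1$. Pull back the admissible arc of length $\delta_1/2$ at $\varphi_{-s_n}y$. It remains admissible as long as its length is at most $\delta$. Hence its length stays at most $\ell(t)\le\delta_1$ for all $t\in[s_n,t_n]$. Also $t_n-s_n\to\infty$.

The arcs at the times $-s_n$ accumulate on a nondegenerate center arc $J$ whose backward orbit stays in $B(K,3\delta)$. Each $x\in J$ satisfies $x\dashv C$, by admissibility. It satisfies $C\dashv x$, because $\ell(t_n)\to0$. So $J\subset C$, contrary to Lemma \ref{l.noarc}.

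Thus $\ell$ is bounded below on both sides, for $t\ge0$. Passing to the limit, every $w\in K$ is the middle of a center arc $J_w$ of some fixed radius $\ell_0$, whose forward orbit stays near $K$ and whose points satisfy $x\dashv C$.

\emph{Step 2: periodic orbits near $K$.} By (G4), some periodic orbits $\gamma_n$ of $X$ accumulate only on $K$. Fix $0<\delta_2\ll\ell_0$.

Suppose that, with $n\to\infty$, arbitrarily short center arcs issuing from points of $\gamma_n$ grow to length $\delta_2$ under forward iteration. Stop at the first such time and take a limit. We get an arc $J\subset J_w$ of length $\delta_2$, for some $w\in K$. Its backward images have length at most $\delta_2$, and its points satisfy $C\dashv x$. So $J\subset C$, again contrary to Lemma \ref{l.noarc}.

Hence there is $\delta_3>0$ such that, for large $n$, the center arcs of radius $\delta_3$ around points of $\gamma_n$ keep radius at most $\delta_2$ forever. The return map along these arcs is an injective map of an interval. So each of their points converges to a periodic orbit within $\delta_2$ of $\gamma_n$.

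Take $p_n\in\gamma_n$ converging to some $w\in K$. For large $n$, the strong unstable disc of $w$ meets the strong stable disc of a point of the arc around $p_n$. The corresponding periodic orbit $\gamma$ satisfies $C\dashv\gamma$. It stays near $K$, so its strong unstable discs have uniform size. It passes within $2\delta_2$ of $w$, so one of these discs meets the strong stable disc of a point of $J_w$. Thus $\gamma\dashv C$, and $\gamma\subset C$. This contradiction excludes (b).
\end{proof}

\section{Multisingular partial hyperbolicity}

\begin{proof}[The proof of Theorem \ref{t.B}]
If $C$ has no critical element, Proposition \ref{p.none} gives $n_-=i-1$ and $n_+=i$, together with items 1 and 4.

Otherwise let $j$ and $j'$ be the least and greatest periodic indices in $C$. Then $n_-\le j\le j'\le n_+$, and $[j,j']\subset\cD$ by Proposition \ref{p.interval}. If $n_-<j$, some regular ergodic measure has $\chi_j\ge0$. Proposition \ref{p.with} with $i=j$ then gives $j-1\in\cD$. If moreover $n_-<j-1$, the same proposition with $i=j-1$ gives a contradiction. Hence $n_-\ge j-1$ and $n_-\in\cD$. Reversing time gives $n_+\le j'+1$ and $n_+\in\cD$. This proves items 1 and 3.

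Dominated splittings of different indices are nested. So item 1 gives the splitting of Definition \ref{d.mph}, with $\dim N^{cs}=n_-$ and $\dim N^{cu}=d-n_+$. It persists by Lemma \ref{l.robust}. We prove the contraction of $G=N^{cs}$ when $n_->0$. The expansion of $N^{cu}$ follows by reversing time.

Every singularity of $C$ has $\Ind(\sigma)\ge p(\sigma)\ge n_-$. If $\Ind(\sigma)=n_-$, then $\chi^s+\chi^u<0$. With products over the singularities of $C$, put
$$h^s_t=\prod_{\Ind(\sigma)=n_-}h^\sigma_t\ \cdot\prod_{\Ind(\sigma)>n_-}(h_t^\sigma)^{-1}.$$
This is the cocycle used in \cite{WY}. The functions $a_t=\log(h^s_t\|\psi_t|_G\|)$ form a subadditive cocycle, and they extend continuously to $\widehat C$.

Every ergodic measure on $\widehat C$ has negative growth rate for $a_t$:
\begin{itemize}
\item For a regular measure, $h^s$ has zero growth by recurrence. The rate is $\chi_{n_-}$, which is negative by the definition of $n_-$.
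\item Above a singularity of index $>n_-$, we have $e^{a_t(e)}\le\mathrm{const}\cdot\|\Phi_t|_{E^{ss}}\|/\|\Phi_te\|$ for unit $e\in E^{cu}$. This decays exponentially, by domination.
\item Above a singularity of index $n_-$, we have $e^{a_t(e)}\le\|\wedge^2\Phi_t|_{E^{cs}}\|$. The growth rate of this bound is $\chi^s+\chi^u<0$.
\end{itemize}
By compactness, there is $T$ with $a_T<-1$ on $\widehat C$. By Lemma \ref{l.robust}, the same inequality holds for the corresponding cocycle of any nearby field, on all orbits which stay near $C$. This proves item 2.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t.A}]
Let $X\notin\overline{HT}$ be generic. Each chain recurrence class has a neighborhood in which the maximal invariant set of every nearby field is multisingular partially hyperbolic. For nontrivial classes this is Theorem \ref{t.B}, and trivial classes are hyperbolic critical elements.

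By Conley's theory \cite{Co}, each class has a basis of neighborhoods in the chain recurrent set which are open, closed and invariant. So the chain recurrent set splits into finitely many disjoint compact invariant sets, each contained in one of the neighborhoods above. Choose small disjoint compact neighborhoods of these sets. By upper semicontinuity, their union contains the chain recurrent set of every $Y$ near $X$. Hence all these $Y$ are multisingular partially hyperbolic. Since generic fields are dense in $\cX\setminus\overline{HT}$, the theorem follows.
\end{proof}

\end{document}
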